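\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\mathbf c}

\begin{document}

\title[Local solvability on the Heisenberg group]{Local solvability of left-invariant differential operators on the three-dimensional Heisenberg group}
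\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the locally solvable left-invariant differential operators $P$ on the three-dimensional Heisenberg group. Nothing is assumed about the order, the homogeneity or the multiplicity of the characteristics. The condition concerns the ordinary differential operators $\pi_\lambda(P^*)$, as $\lambda\to\pm\infty$, near finitely many Puiseux curves in the phase plane. It amounts to the maximal rank of finitely many matrices of formal series. We also characterize local solvability for operators $P(t,D_t,D_x)$ in the plane which have analytic coefficients and for which $t=0$ is non-characteristic.
\end{abstract}

\maketitle

\section{Introduction and statement of the result}

The first linear partial differential equation without solutions, due to Lewy \cite{Lewy}, is left-invariant on the three-dimensional Heisenberg group $\He$. Local solvability was later understood for differential operators of principal type \cite{NT}. For multiple characteristics there is no general theory, and invariant operators on $\He$ remain a basic model. In this paper we determine which of them are locally solvable.

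Let $X,Y,T$ be a basis of the left-invariant vector fields, with $[X,Y]=T$ central. We write $(p,c)\in\R^2\times\R$ for $\exp(p_1X+p_2Y+cT)$. The operators under study are
\begin{equation}\label{P}
P=\sum_{\alpha,\beta,\gamma}a_{\alpha\beta\gamma}X^\alpha Y^\beta T^\gamma\ne0,\qquad a_{\alpha\beta\gamma}\in\C,
\end{equation}
where the sum is finite. We denote the formal adjoint by $P^*$ and the $L^2$ norm by $\|\cdot\|$, and we put $D=-i\partial$.

\begin{definition}
A differential operator $P$ is locally solvable at the origin if the origin has a neighborhood $U$ such that $Pu=f$ has a solution $u\in\mathcal D'(U)$ for every $f\in C_c^\infty(U)$.
\end{definition}

Most of the known results concern operators which are homogeneous under the dilations of $\He$; see \cite{Mu} for a survey. Rothschild \cite{Ro} gave criteria in terms of representations. Corwin and Rothschild \cite{CR} proved that a homogeneous $P$ is not solvable if $P^*$ annihilates a non-zero Schwartz function. Winfield \cite{W1}, using the asymptotic analysis of Christ \cite{Ch}, settled the homogeneous operators on $\He$ with simple characteristic roots. Without homogeneity, there are the sufficient condition of Corwin \cite{Co} and results on classes of second order operators \cite{St,MZ}. The closest work to ours is \cite{W2}, which adds terms of lower degree to the operators of \cite{W1}. To our knowledge no necessary and sufficient condition was known for \eqref{P}.

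An example shows what changes in the general case. Let $a\neq0$ and
\begin{equation}\label{ex}
P=(X-iY)^n+aT^k,\qquad n\geq1,\ k\geq0.
\end{equation}
Then $P^*$ has Schwartz null vectors in all the Schr\"odinger representations of one sign, as in Lewy's example. Nevertheless we shall see that $P$ is locally solvable exactly when $2k\geq3n$. The null vectors move in the phase plane as the representation varies, and they obstruct solvability only if they move slowly in comparison with their width. Our condition is therefore stated in moving boxes whose shape depends on the velocity.

An \emph{arc} is a real function of $\lambda\to+\infty$ given by a convergent Puiseux series $\sum_{j\geq j_0}c_j\lambda^{-j/l}$. An \emph{admissible curve} is a pair of arcs $Z(\lambda)\in\R^2$ with $Z=o(\lambda^2)$. A \emph{frame} for $Z$ is a $2\times2$ matrix $S$ of arcs such that $\det S>0$ and
\begin{equation}\label{frame}
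|Sp|\asymp|p|+|Z'(\lambda)\cdot p|,\qquad p\in\R^2 .
\end{equation}
If $Z'$ is bounded, $S=I$ is a frame. Otherwise we have the \emph{standard frame}, whose rows are $Z'$ and a unit vector orthogonal to $Z'$. We put $\hbar=\lambda^{-1}\det S$. Then $\hbar\asymp(1+|Z'|)/\lambda$, which tends to $0$ like a power of $\lambda$. The formula
\begin{equation}\label{rep}
\pi_\lambda^{Z,S}(p,c)v(t)=e^{i\lambda c+iZ\cdot p}\,e^{is_2(t+s_1/2)/\hbar}\,v(t+s_1),\qquad (s_1,s_2)=Sp,
\end{equation}
defines a representation of $\He$ on $L^2(\R)$. It is equivalent to the Schr\"odinger representation $\pi_\lambda=\pi_\lambda^{0,I}$, in which $X,Y,T$ act as $\partial_t,\,i\lambda t,\,i\lambda$. We write $\zeta=(\sigma,t)$, and $\chi^w=\chi^w(\hbar D_t,t)$ for the Weyl quantization of a function $\chi(\zeta)$.

\begin{definition}\label{defreg}
A left-invariant operator $Q$ is regular along $Z$ if there are $N$ and $\chi\in C_c^\infty(\R^2)$, equal to $1$ near $0$, such that
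\begin{equation}\label{reg}
\|v\|\leq\lambda^N\big(\|\pi_\lambda^{Z,S}(Q)v\|+\|(1-\chi^w)v\|\big),\qquad v\in\cS(\R),
\end{equation}
for all $\lambda$ in some sequence tending to $+\infty$.
\end{definition}

The choice of the frame is irrelevant. To account for negative $\lambda$ we put $Q_+=P^*$, and we let $Q_-$ be the image of $P^*$ under the automorphism $(X,Y,T)\mapsto(X,-Y,-T)$.

\begin{theorem}\label{main}
For $P$ as in \eqref{P} the following are equivalent.
\begin{enumerate}
\item[(i)] $P$ is locally solvable.
\item[(ii)] There are a neighborhood $U$ of the origin and constants $C,K$ such that $\|u\|\leq C\|P^*u\|_{C^K}$ for $u\in C_c^\infty(U)$.
\item[(iii)] $Q_+$ and $Q_-$ are regular along every admissible curve.
\end{enumerate}
It suffices to check {\rm(iii)} on a finite set of curves determined by $P$.
\end{theorem}

Regularity along a curve is a finite-dimensional condition. We shall attach to $Q$ and $Z$ a rectangular matrix $\cM_Z(\lambda)$. Its entries are finite sums of terms $e^{i\psi(\lambda)}a(\lambda)$, where $\psi$ is an elementary real phase and $a$ has a complete expansion in powers of $\lambda$ and $\log\lambda$. By Proposition \ref{micro}, \emph{$Q$ is regular along $Z$ if and only if some maximal minor of $\cM_Z$ has a non-zero expansion}. The expansions are obtained by solving recursively ordinary differential equations without parameter. They involve the connection constants of these equations, as already happens in the homogeneous case.

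The method also applies to the following class in the plane.

\begin{theorem}\label{plane}
Let $P=\sum_{j+k\leq m}a_{jk}(t)D_t^jD_x^k$, where the $a_{jk}$ are complex-valued and analytic near $0$, and $a_{m0}(0)\neq0$. Then $P$ is locally solvable at the origin if and only if, for each sign, there are $\delta>0$ and $N$ such that
\begin{equation}\label{planeest}
\|v\|\leq\lambda^N\|P^*(t,D_t,\pm\lambda)v\|,\qquad v\in C_c^\infty(-\delta,\delta),
\end{equation}
for all $\lambda$ in some sequence tending to $+\infty$.
\end{theorem}

In Section 2 we diagonalize systems with a large parameter between their turning points, with no separation assumption on the eigenvalues. Section 3 matches the resulting solutions, and Section 4 applies this to $\pi_\lambda^{Z,S}(Q)$ by a microlocal factorization. The theorems are proved in Section 5, and Section 6 contains examples.

The proof uses in an essential way that the representations act on functions of one variable. It does not extend to the higher Heisenberg groups, where solvability can depend on Diophantine properties of the coefficients \cite{MR}.

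\section{Reduction to diagonal form}

Decompositions of a neighborhood of a turning point go back to Iwano and Sibuya \cite{IS}. For complete expansions in special cases see \cite{FS,Su}. We need such expansions for arbitrary analytic systems. As in Kedlaya's study of flat connections \cite{Ke}, we argue at one valuation at a time and conclude by compactness.

We put $h=1/\lambda$. All statements are meant for large $\lambda$, and the exponent $N$ may change from line to line. Arcs form an ordered field, and its complexification is algebraically closed. An \emph{interval} $J=[\alpha,\beta]$ is a set $\{(t,h):\alpha\leq t\leq\beta\}$, where $\alpha<\beta$ are arcs. A function of $\lambda$, or of $(t,\lambda)$, is \emph{flat} if it is $O(\lambda^{-\infty})$ with all its derivatives.

By subanalytic we mean globally subanalytic. We use three consequences of the preparation theorem \cite{LR}.
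\begin{enumerate}
\item[(S1)] A real subanalytic function of $h$ is an arc.
\item[(S2)] Given a real continuous subanalytic function on an interval, the interval can be divided into finitely many intervals on which the function does not change sign.
\item[(S3)] For small $\kappa,\delta>0$, a subanalytic function of $(t,h)$ is either zero or comparable in modulus to a monomial $h^a|t|^b$ on each of the sets $h^\kappa\leq\pm t\leq\delta$.
\end{enumerate}

Let $\cP_s$ be the space of smooth functions of a small variable $w>0$ which have an asymptotic expansion $\sum_jw^{s_j}p_j(\log w)$, differentiable term by term. Here the $p_j$ are polynomials and the $s_j\geq s$ are real and increase to $+\infty$. We write $\cP$ for $\bigcup_s\cP_s$ in the variable $h$.

Let $R=R_{w,y}$ be the ring of formal series $\sum_{k\geq0}f_k(w)y^k$ whose coefficients are holomorphic in a common disc about $w=0$, the disc depending on the series. Its units are the series with $f_0(0)\neq0$. Let $\cA$ be the class of functions $h^{-N}a(t,h^{1/l})$, where $a(t,y)$ is smooth near $(0,0)$ and its Taylor series in $y$ belongs to $R_{t,y}$. We study the system
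\begin{equation}\label{sys}
\partial_tv=Av,\qquad A\in\cA^{m\times m},\qquad |A|\leq C\lambda^n,\quad n\geq0.
\end{equation}
We fix an integer $N_0\geq1$ such that $h^{N_0}A$ is smooth in $(t,h^{1/l})$.

Let $\cU$ be an ultrafilter on $\{(t,h):h>0\}$ which converges to $(0,0)$. Put $\theta_0=0$. If $(t-\theta_j)/h^\gamma$ has a finite limit $c\neq0$ along $\cU$ for some rational $\gamma$, put $\gamma_{j+1}=\gamma$ and $\theta_{j+1}=\theta_j+ch^\gamma$. Then $0<\gamma_1<\gamma_2<\cdots$, and one of the following cases occurs.
\begin{enumerate}
\item[(O)] $|t-\theta_j|\leq h^{N_0}$ along $\cU$, for some $j$.
\item[(A)] The process stops at some $\theta=\theta_j$, and $r=|t-\theta|\geq h^{N_0}$ along $\cU$.
\item[(B)] The process does not stop, and $\gamma_j\leq N_0$ for all $j$.
\end{enumerate}
In cases (A) and (B) we define monomials, charts $(w,y)$ and a derivation $\vartheta=\ell\,\partial_t$.

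In case (A) we may assume by symmetry that $t>\theta$ along $\cU$, and we take $\ell=r$. The monomials are the functions $h^ar^b$ with $a,b\in\mathbb Q$. Each of them, except $1$, tends to $0$ or to $\infty$ along $\cU$; those tending to $0$ are called small. Put $\ord(h^ar^b)=a+b\gamma$, where $\gamma=\lim_\cU\log r/\log h$. A small monomial is \emph{fast} if its order is positive, and \emph{slow} otherwise. Slow monomials exist only if $\gamma$ is rational, and then they are the positive powers of one monomial $w_0$.

A chart is a pair of multiplicatively independent small monomials $w,y$ with the following properties: $y$ is fast; $w$ is slow if $\gamma\in\mathbb Q$; and $r$ and $h^{1/l}$ are products of non-negative integer powers of $w$ and $y$, with $y$ dividing $h^{1/l}$. Here $l$ is enlarged so that $\theta$ is a polynomial in $h^{1/l}$.

Any finitely many small monomials are such products in a suitable chart, the fast ones being divisible by $y$. Indeed, if $\gamma\in\mathbb Q$ take $w=w_0^{1/k}$ and $y=h^{1/k}w^{-k'}$, with $k$ sufficiently divisible and $k'$ large. If $\gamma\notin\mathbb Q$, enclose the exponents $(a,b)$ in the interior of a rational cone contained in $\{a+b\gamma>0\}\cup\{0\}$, and take high roots of its two generators. In particular any two charts have a common refinement.

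In case (B) the monomials are the $h^a$ with $a\in\mathbb Q$. We put $\ord h^a=a$ and call $h^a$ fast if $a>0$. The charts are $w=(t-\theta_j)/h^{\gamma_j}$, $y=h^{1/k}$, with $j\geq1$ and $k$ sufficiently divisible. In such a chart we take $\ell=h^{\gamma_j}$, so that $\vartheta=\partial_w$.

In both cases $w,y\to0$ along $\cU$, the derivation $\vartheta$ preserves each $y^kR$, and $\vartheta\mu/\mu$ is constant for every monomial $\mu$. Passing to a finer chart embeds $R$ into the ring of the new chart. Let $\cK$ be the union of these rings, with the monomials inverted. Taking Taylor series in $y$, we regard $A$ as a matrix over $\cK$.

\begin{lemma}\label{field}
In a suitable chart, every non-zero element of $\cK$ is a monomial times a unit of $R$. In particular $\cK$ is a differential field.
\end{lemma}

\begin{proof}
Let $0\neq f\in R$. In case (A), the monomials $w^iy^k$ occurring in $f$ have finitely many minimal elements $\mu_1,\dots,\mu_s$ for divisibility. Let $\mu_1$ be the largest along $\cU$, and take a finer chart in which all $\mu_i/\mu_1$ belong to $R$. There $f/\mu_1$ is a unit.

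In case (B), the formal theorems of Weierstrass and Puiseux express $f$ as the product of a power of $h$, a unit of $\C[[w,y]]$ and finitely many factors $t-\rho_i(h)$. The $\rho_i$ are formal Puiseux series. Since $(\gamma_j)$ is bounded and strictly increasing, for large $j$ the exponent $\gamma_j$ occurs in no $\rho_i$. So $\theta_j-\rho_i$ has order at most $\gamma_j$. In the $j$th chart $t-\rho_i=h^{\gamma_j}w+\theta_j-\rho_i$ is then a power of $h$ times a series with non-zero constant term. The same follows for $f$.
\end{proof}

\begin{lemma}\label{split}
In a suitable chart, a substitution $v=Gz$ with $G\in GL_m(\cK)$ transforms \eqref{sys} into a direct sum of systems
\begin{equation}\label{block}
\vartheta z=(\omega+B)z .
\end{equation}
Here $w^sB$ has entries in $R$ for some $s\geq0$, and $s=0$ unless $w$ is a slow monomial. The scalar $\omega$ is either zero, or a convergent unit times a monomial $\mu$ with
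\begin{equation}\label{size}
\ord\mu\geq\min(0,\ord\ell-n).
\end{equation}
\end{lemma}

\begin{proof}
We first obtain \eqref{block}, with some $\omega\in\cK$, for an arbitrary system over $\cK$. This form persists in finer charts, so we may use induction on $m$. By the cyclic vector lemma \cite[Chapter 2]{PS}, the system is equivalent to a scalar equation
\[
\partial_t^mu+a_1\partial_t^{m-1}u+\dots+a_mu=0 .
\]
Replacing $\partial_t$ by $\partial_t-a_1/m$ changes the system by a scalar, so we may assume $a_1=0$. By Lemma \ref{field} each non-zero $a_j$ is a unit times a monomial $\mu_j$. Let $\varrho$ be the largest of the $\mu_j^{1/j}$ along $\cU$, or $\varrho=1/\ell$ if all $a_j$ vanish. In a finer chart all $a_j/\varrho^j$ belong to $R$. The vector $z=(\varrho^{-j}\partial_t^ju)_{0\leq j<m}$ satisfies
\[
\vartheta z=(\ell\varrho\,C+C')z,
\]
where $C'$ is constant and $C$ is the companion matrix of $x^m+\sum_j(a_j/\varrho^j)x^{m-j}$.

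If $\ord(\ell\varrho)\geq0$, this has the form \eqref{block} in a finer chart. Otherwise we may assume that $\mu_0=1/(\ell\varrho)$ belongs to $yR$, and the system reads $\mu_0\vartheta z=(C+\mu_0C')z$. The matrix $C(0,0)$ has trace zero and is not nilpotent, so it has two different eigenvalues. Hence $C(w,0)$ can be block diagonalized holomorphically on a disc, with two blocks of disjoint spectra. Since $\mu_0\vartheta$ raises the order in $y$, the off-diagonal blocks of the system can be removed order by order in $y$. Each step is a Sylvester equation, solvable on the same disc. The induction hypothesis now applies to the two diagonal blocks.

If $\omega\neq0$, write it as a monomial $\mu$ times a unit, and truncate the unit at a high power of $y$. In a finer chart the discarded part of $\omega$ lies in $R$, and we include it in $B$.

For \eqref{size}, fix the final chart. Extend $\ord$ to series as the least order of their terms, with $\ord w=0$ in case (B). The operator $\vartheta-\ell A$ lowers the order of a vector by at most $\max(0,n-\ord\ell)$. If $\ord\mu<0$, then $\vartheta-\omega-B$ lowers it by exactly $-\ord\mu$. Since $G^{\pm1}$ change orders by a bounded amount, comparing high powers of the two operators gives \eqref{size}.
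\end{proof}

\begin{lemma}\label{scalar}
Let $\varkappa$ be a polynomial in $w^{-1/l}$ and let $f\in\cP_s$. Then the equation $wx'-\varkappa x=f$ has a solution $x\in\cP_s$.
\end{lemma}

\begin{proof}
If $\varkappa$ is constant, a formal solution is found term by term. Otherwise $-\sum_j(\varkappa^{-1}w\partial_w)^j(f/\varkappa)$ is one. By Borel's lemma we may therefore assume that $f=O(w^\infty)$ with all derivatives. Put
\[
x(w)=\int_{w_1}^w\exp\Big(\int_{w'}^w\varkappa(\tau)\frac{d\tau}{\tau}\Big)f(w')\frac{dw'}{w'} .
\]
If $\re\varkappa$ is bounded above, take $w_1=0$; the exponential is then at most $(w/w')^C$. If $\re\varkappa\to+\infty$, take $w_1>0$; the exponential is then at most $C_k(w/w')^k$ for $w\leq w'\leq w_1$ and every $k$. In both cases $x=O(w^\infty)$, and the equation gives the same for the derivatives.
\end{proof}

A \emph{center} for an interval $J$ is an arc $\theta$ such that $r=|t-\theta|\geq h^N$ on $J$. A function $F$ on $J$ is a \emph{symbol of weight} $\Xi$ if, in the coordinates $(r,\lambda)$,
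\[
|(r\partial_r)^i(\lambda\partial_\lambda)^jF|\leq C_{ij}\,\Xi\qquad\text{for all }i,j.
\]
We simply say symbol when $\Xi$ is a power of $\lambda$.

\begin{proposition}\label{normal}
Let $A$ be as in \eqref{sys} and let $\eps_0>0$. There are $\delta>0$ and arcs $-\delta=\tau_0<\tau_1<\dots<\tau_\nu=\delta$, with $\tau_k\to0$ for $0<k<\nu$, with the following property. Each interval $J_k=[\tau_{k-1},\tau_k]$ carries a bounded center, an invertible matrix $F$ and a diagonal matrix $\Omega$ such that:
\begin{enumerate}
\item[(a)] $F$ and $F^{-1}$ are symbols, and $\partial_tF-AF+F\Omega$ is flat;
\item[(b)] $\Omega$ is subanalytic, and the real parts of its entries do not change sign;
\item[(c)] for all arcs $\alpha,\beta$ in $J_k$, the entries of $F(\alpha(\lambda),\lambda)$ belong to $\cP$, and those of $\int_\alpha^\beta\Omega\,dt$ have the form $g_1+g_2\log\lambda$ with complex arcs $g_1,g_2$;
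\item[(d)] $r\Omega$ is a symbol of weight $\lambda^{\eps_0}(1+r\lambda^n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call an interval good if it carries data satisfying (a), (c) and (d), with $\Omega$ subanalytic. We claim that every ultrafilter $\cU$ as above contains a good interval. Then finitely many good intervals cover a set $\{|t|\leq\delta,\ 0<h\leq\delta\}$; otherwise these sets and the complements of the good intervals would lie in a common ultrafilter. Subintervals of good intervals are good. So we obtain a subdivision, which we refine by (S2) to get (b). Decreasing $\delta$, we arrange that $\tau_k\to0$ for $0<k<\nu$.

We prove the claim. In case (O), the system in the variable $w=(t-\theta_j)/h^{N_0}\in[-1,1]$ has coefficients smooth in $(w,h^{1/l})$. We take $\Omega=0$, the center $\theta_j-2h^{N_0}$, and for $F$ the fundamental matrix equal to $I$ at $w=0$.

In the other cases we apply Lemma \ref{split}, and we realize the formal series by smooth functions of $(w,y)$, using Borel's lemma. The errors vanish to infinite order at $y=0$. They are flat on the intervals chosen below, because there $y$ is at most a positive power of $h$ and all monomials are polynomially bounded. It is enough to treat one block \eqref{block}, since the intersection of finitely many intervals of $\cU$ belongs to $\cU$.

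In case (B) take $J=\{|w|\leq\delta\}$, with center $\theta_j-2\delta\ell$, so that $r\asymp\ell$. Let $U$ be the fundamental matrix of $\partial_wz=Bz$ equal to $I$ at $w=0$. It is smooth in $(w,y)$. Then $F=GU$ and $\Omega=\omega/\ell$ satisfy (a) and (c), and (d) follows from \eqref{size}.

In case (A) take the center $\theta$. We have $y=\eps w^{-C_0}$, where $\eps$ is a positive power of $h$ and $C_0\geq0$ is rational. In the coordinates $(w,\eps)$ we have $\vartheta=\alpha_0w\partial_w$, with a constant $\alpha_0\neq0$, and
\[
B\sim\sum_{k\geq0}\eps^kB_k(w),\qquad B_k\in\cP_{-s-C_0k},
\]
where $B_0$ is meromorphic at $0$. If $w$ is fast, we first refine the chart so that both old variables are divisible by $y$; then $B_0$ is constant.

By the theorem of Hukuhara and Turrittin \cite[Theorem 19.1]{Wa}, there is a matrix $H(w)$, with $H^{\pm1}\in\cP_{-K}$ for some $K\geq0$, such that
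\[
\vartheta H=B_0H-H(\Lambda+\Theta).
\]
Here $\Lambda$ is diagonal and polynomial in a root of $1/w$, and $\Theta$ is constant, strictly triangular and commutes with $\Lambda$. If $w$ is fast we take $H$ and $\Lambda$ constant. For $k\geq1$ put $\tilde B_k=H^{-1}B_kH$. Then $\tilde B_k\in\cP_{-C_1k}$, where $C_1=C_0+s+2K$ if $w$ is slow, and $C_1=C_0$ if $w$ is fast. Put $U_0=I$ and consider the equations
\[
\vartheta U_k-[\Lambda+\Theta,U_k]=\sum_{j=1}^k\tilde B_jU_{k-j},\qquad k\geq1.
\]
Each is a triangular system of equations of the type in Lemma \ref{scalar}. So there are solutions $U_k\in\cP_{-C_1k}$ on a fixed interval $0<w\leq\delta$.

Choose a rational $c>0$ such that $cC_1<1$ and $w\geq\eps^c$ along $\cU$. If $w$ is slow, every small $c$ will do. If $w$ is fast, such a $c$ exists because $\ord\eps-C_0\ord w=\ord y>0$. On $J=\{\eps^c\leq w\leq\delta\}$ the function $\eps^kU_k$ is a symbol of weight $\eps^{k(1-cC_1)/2}$. Let $U=I+o(1)$ be an asymptotic sum of $\sum\eps^kU_k$. Then
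\[
F=GHUw^{\Theta/\alpha_0},\qquad\Omega=(\omega+\Lambda)/r
\]
satisfy (a). Along an arc in $J$ the functions $w$ and $y$ are arcs, which gives the first part of (c). The entries of $r\Omega$ are convergent Laurent series in $y$ and a root of $w$. Their primitives for $\vartheta$ are series of the same kind, plus complex arcs times $\log w$. This gives the second part of (c). Finally we take $c$ so small that $|\Lambda|\leq C\lambda^{\eps_0}$ on $J$. By \eqref{size}, one of the inequalities $\mu\leq\lambda^{\eps_0}$ and $\mu\leq\lambda^{\eps_0}r\lambda^n$ holds along $\cU$. Restricting $J$ by this inequality, we obtain (d).
\end{proof}

\begin{remark}\label{compact}
Suppose that $A$ is of class $\cA$ near each point of $[-1,1]$, after a translation. By compactness, the whole of $[-1,1]$ has a subdivision satisfying (a)--(d).
\end{remark}

\section{Matching of the solutions}

A \emph{phase} is a finite real linear combination of the functions $\log\lambda$, $\lambda^s$ and $\lambda^s\log\lambda$, with $s>0$. Let $\cT$ be the ring of finite sums $\sum e^{i\psi_j}a_j$, where the $\psi_j$ are phases and $a_j\in\cP$.

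\begin{lemma}\label{lower}
Let $f=\sum e^{i\psi_j}a_j\in\cT$, with distinct phases. Either all $a_j$ are flat, or there is $N$ such that $|f|\geq\lambda^{-N}$ outside a set of finite measure.
\end{lemma}

\begin{proof}
We may drop the flat terms and assume that $d\geq1$ terms remain. Each $a_j$ is then asymptotic to some $c\lambda^s\log^l\lambda$ with $c\neq0$, and $\lambda a_j'/a_j$ has a finite real limit. The operator $a_1\partial_\lambda-a_1'-i\psi_1'a_1$ has coefficients in $\cP$ and annihilates the first term. It replaces $a_j$ by
\[
a_1a_j\Big(\frac{a_j'}{a_j}-\frac{a_1'}{a_1}+i(\psi_j'-\psi_1')\Big).
\]
For $j>1$ this is not flat, since $\lambda|\psi_j'-\psi_1'|$ is bounded away from zero. After $d-1$ such steps one term is left. Hence $\sum_{k<d}|f^{(k)}|\geq\lambda^{-N_1}$ for some $N_1$.

The derivatives of $f$ of order at most $d$ are polynomially bounded. So $[j,j+1]$ is the union of $O(j^{N_2})$ intervals, on each of which $|\re f^{(k)}|$ or $|\im f^{(k)}|$ is at least $cj^{-N_1}$, for some $k<d$. By the elementary sublevel set estimate, the set $\{|f|<\lambda^{-N}\}$ has measure $O(j^{(N_1-N)/d})$ in each of these intervals. For large $N$ the total measure is finite.
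\end{proof}

Let $L=\partial_t-A$, and consider a subdivision satisfying (a)--(d), with matrices $F_k,\Omega_k$ on $J_k$. The \emph{initial point} of an entry $\omega$ of $\Omega_k$ is $\tau_{k-1}$ if $\re\omega\leq0$, and $\tau_k$ otherwise. Let $\Phi_k$ be the primitive of $\Omega_k$ whose entries vanish at their initial points. Their real parts do not increase as $t$ moves away from these points. Suppose that $v$ is smooth on $J_k$. Integrating each component of $z=F_k^{-1}v$ from its initial point, we find
\begin{equation}\label{duh}
v=F_ke^{\Phi_k}\bc_k+O(\lambda^N)\|Lv\|+O(\lambda^{-\infty})\|v\|_\infty\qquad\text{on }J_k,
\end{equation}
where $\bc_k\in\C^m$ collects the initial values.

For $\bc=(\bc_1,\dots,\bc_\nu)$, let $v_\bc$ be the function equal to $F_ke^{\Phi_k}\bc_k$ on $J_k$ and to zero outside $[\tau_0,\tau_\nu]$. The \emph{matching matrix} $\cM(\lambda)$ is the matrix, with $m(\nu+1)$ rows and $m\nu$ columns, which maps $\bc$ to the jumps of $v_\bc$ at $\tau_0,\dots,\tau_\nu$. Its entries belong to $\cT$. This follows from (c), since a bounded function $\exp(g_1+g_2\log\lambda)$ is either flat or of the form $e^{i\psi}a$.

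In the next statement we use the subdivision of Proposition \ref{normal}, with one adjustment. We decrease $\delta$ and insert the arcs $\pm h^{\kappa_0}$, where $0<\kappa_0<1$ is small and rational, so that (S3) applies to the entries of $\re\Omega$ on the two outer intervals.

\begin{proposition}\label{dich}
{\rm(I)} If some maximal minor of $\cM$ is not flat, there is $N$ such that, for $\lambda$ outside a set of finite measure,
\begin{equation}\label{odeest}
\|v\|\leq\lambda^N\|Lv\|,\qquad v\in C_c^\infty(\tau_0,\tau_\nu).
\end{equation}

{\rm(II)} If all maximal minors are flat, there are $\kappa>0$ and, for every large $\lambda$, a function $v_\lambda\in C_c^\infty(-h^\kappa,h^\kappa)$ such that $\|v_\lambda\|=1$ and $\partial_t^jLv_\lambda=O(\lambda^{-\infty})$ for all $j$.

If moreover $A=O(\lambda)$, there is a smooth $V(t,\lambda)$, supported in $|t|\leq2h^\kappa$, such that $LV$ is flat, $\|V(\cdot,\lambda)\|\geq\lambda^{-N}$ outside a set of finite measure, and
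\begin{equation}\label{slow}
|\partial_\lambda^kV|\leq C_k\lambda^{N-k\kappa/2},\qquad k\geq0.
\end{equation}
\end{proposition}

\begin{proof}
(I) Since $v$ has no jumps, \eqref{duh} gives $|\cM\bc|\leq\lambda^N\|Lv\|+O(\lambda^{-\infty})\|v\|_\infty$. By Cramer's rule and Lemma \ref{lower}, $|\bc|\leq\lambda^N|\cM\bc|$ outside a set of finite measure. Inserting this in \eqref{duh} yields \eqref{odeest}. The argument works for any subdivision satisfying (a)--(c).

(II) The least singular value of $\cM$ is $O(\lambda^{-\infty})$. So for every $\lambda$ there is a unit vector $\bc$ with $\cM\bc=O(\lambda^{-\infty})$. We have $\lambda^{-N}\leq\|v_\bc\|_\infty\leq\lambda^N$.

We show that $v_\bc$ is concentrated near $t=0$. Consider an entry $\omega$ of $\Omega_\nu$ on $J_\nu=[h^{\kappa_0},\delta]$, and the corresponding component $z$ of $e^{\Phi_\nu}\bc_\nu$. The condition at $\delta$ gives $z(\delta)=O(\lambda^{-\infty})$. If $\re\omega\geq0$, or if $t\re\omega$ is bounded, it follows that $z=O(\lambda^{-\infty})$ on $J_\nu$. Otherwise $-t\re\omega\asymp h^at^b$ is unbounded on $J_\nu$, so $a+b\kappa_1<0$ for some $\kappa_1\in(0,\kappa_0)$. Integrating $\re\omega$ over $[h^{\kappa_1},2h^{\kappa_1}]$ shows that $z=O(\lambda^{-\infty})$ for $t\geq2h^{\kappa_1}$. The interval $J_1$ is treated in the same way. Thus $v_\bc=O(\lambda^{-\infty})$ for $|t|\geq h^\kappa/2$, with some rational $\kappa\in(0,1)$.

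By the equation, the $t$-derivatives of $v_\bc$ are also $O(\lambda^{-\infty})$ there, and so are their jumps at the $\tau_k$. By Borel's lemma we can remove all the jumps with a correction whose derivatives are $O(\lambda^{-\infty})$. Cutting off and normalizing, we obtain $v_\lambda$.

Now let $A=O(\lambda)$. In the variable $\tilde t=t/h^\kappa$ the matrix of the system is $O(\lambda^{1-\kappa})$. Apply Remark \ref{compact} on $|\tilde t|\leq1$, with $n=1-\kappa$ and $\eps_0=\kappa/4$. All maximal minors of the new matching matrix $\tilde\cM$ are flat, for otherwise (I) would contradict the existence of $v_\lambda$. Take a non-flat minor of the largest possible size, and adjoin one more column to it. The cofactors form a vector $\bc$ such that $\tilde\cM\bc$ is flat and one entry of $\bc$ is not flat. Let $V$ be the function $v_\bc$ with its jumps removed by a flat correction supported in $|\tilde t|\leq2$. Then $LV$ is flat, and Lemma \ref{lower} gives the lower bound for $\|V\|$.

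By (d), all derivatives $(\lambda\partial_\lambda)^j\Phi_k$, taken at fixed $r$ or along the endpoints, are $O(\lambda^{1-\kappa/2})$. Hence each application of $\lambda\partial_\lambda$ to $\tilde\cM$, to $\bc$, or to $v_\bc$ at fixed $r$, costs at most a factor $\lambda^{1-\kappa/2}$. By the equation, each application of $\partial_{\tilde t}$ costs at most $\lambda^{1-\kappa}$. The operators $\lambda\partial_\lambda$ at fixed $t$ and at fixed $r$ differ by $(\kappa\tilde t-\lambda\theta')\partial_{\tilde t}$, where $\theta$ is the bounded center. This proves \eqref{slow}.
\end{proof}

For polynomial coefficients we also need an estimate on the whole line.

\begin{lemma}\label{line}
Let $A$ be a polynomial in $t$ whose coefficients are matrices of complex arcs. There are $N$ and finitely many arcs $t_k$ such that
\[
\|v\|\leq(\lambda+|t'|)^N\|Lv\|
\]
for every smooth $v$ supported in a real interval of length at most $1/2$ which contains $t'$ and none of the points $t_k(\lambda)$.
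\end{lemma}

\begin{proof}
We use the formal Hukuhara--Turrittin theorem at $t=\infty$ over the algebraically closed field of complex arcs \cite[Chapter 3]{PS}. It gives an invertible matrix $G$ of formal Puiseux series in $1/t$ such that
\[
G^{-1}(AG-\partial_tG)=\Omega+B,
\]
where $\Omega$ is a diagonal matrix of Puiseux polynomials and $B=O(1/t)$. This remains true if $G$ is truncated at a high order, and $B$ is then rational in a root of $t$. Consequently there is $n$ such that, for $t\geq\lambda^n$, we have $|G^{\pm1}|\leq t^N$ and $|B|\leq1$, and the entries of $\re\Omega$ do not change sign. Suppose $v$ is supported in this region. Integrating each component of $z=G^{-1}v$ from the appropriate side, we get $\|z\|_\infty\leq\|G^{-1}Lv\|_{L^1}+\frac12\|z\|_\infty$. The region $t\leq-\lambda^n$ is similar.

On $|t|\leq\lambda^n$ we apply Remark \ref{compact} in the variable $t/\lambda^n$, and we let the $t_k$ be all the endpoints of the subdivision. If $v$ is supported inside one of its intervals, then $\bc_k=0$ in \eqref{duh}, and the estimate follows.
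\end{proof}

\section{Microlocal factorization}

We use the standard semiclassical calculus \cite{Zw}. A left-invariant operator $Q\neq0$ is the symmetrization of $q(-iX,-iY,-iT)$ for a unique polynomial $q(\xi,\lambda)$, $\xi\in\R^2$. By \eqref{rep}, the Weyl symbol of $\pi_\lambda^{Z,S}(Q)$ is $q(\xi,\lambda)$, with
\begin{equation}\label{xi}
\xi=Z+\hbar^{-1}S^{\mathsf T}\zeta .
\end{equation}
Any two of the representations \eqref{rep} are intertwined by a unitary operator which preserves Weyl symbols, regarded as functions of $\xi$. For two frames of the same curve, the variables $\zeta$ are related by a bounded linear map with bounded inverse. Moreover \eqref{reg} persists, with a larger $N$, if $\chi$ is replaced by a cutoff with sufficiently small support. So Definition \ref{defreg} does not depend on the frame, and neither does condition (iii) of Proposition \ref{micro} below.

We now separate an elliptic factor, after a linear symplectic change of variables. The corresponding step at a point at infinity, for a fixed operator with polynomial coefficients, is in Nicola and Rodino \cite[Sections 3 and 4]{NR}.

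Divide $\pi_\lambda^{Z,S}(Q)$ by a suitable power of $\lambda$. We obtain a polynomial $Q_Z$ in $t$ and $\hbar D_t$ whose coefficients are convergent power series in $y=h^{1/l}$, and whose symbol $q_0(\sigma,t)$ at $y=0$ is not zero. We choose $l$ so that $\hbar$ is a power series in $y$; it has no constant term. Multiplying $S$ by a constant rotation, we may assume that $q_0(\sigma,0)$ vanishes to a finite order $k\geq0$ at $\sigma=0$.

By the Weierstrass theorem $q_0=e_0w_0$, where $e_0,w_0$ are polynomials in $\sigma$ with coefficients holomorphic in $t$, the factor $w_0$ is monic, $w_0(\sigma,0)=\sigma^k$ and $e_0(0,0)\neq0$. Their resultant has no zeros in a disc about $t=0$. On this disc every equation $e_0w_j+e_jw_0=r_j$ with $\deg_\sigma r_j\leq\deg_\xi q$ has a solution with $\deg_\sigma w_j<k$ and $\deg_\sigma e_j\leq\deg_\xi q-k$. Solving such equations order by order in $y$, and using Borel's lemma, we obtain near $t=0$
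\begin{equation}\label{fact}
Q_Z=EW+Q_\infty,\qquad W=(\hbar D_t)^k+\sum_{j=1}^kb_j(t,y)(\hbar D_t)^{k-j}.
\end{equation}
Here $Q_\infty$ is a differential operator with flat coefficients, $E$ is a differential operator with symbol $e_0+O(y)$, and the $b_j\in\cA$ are smooth with $b_j(0,0)=0$.

The equation $Wv=0$ is a system for the vector $((\hbar D_t)^jv)_{j<k}$, with a matrix $A\in\cA^{k\times k}$ such that $A=O(1/\hbar)=O(\lambda)$. Let $\cM_Z$ be its matching matrix. For $k=0$ we agree that $\cM_Z$ has the single maximal minor $1$.

\begin{proposition}\label{micro}
The following are equivalent.
\begin{enumerate}
\item[(i)] $Q$ is regular along $Z$.
\item[(ii)] Some maximal minor of $\cM_Z$ is not flat.
\item[(iii)] For some $N$ and $\chi$, \eqref{reg} holds for all $\lambda$ outside a set of finite measure.
\end{enumerate}
If these conditions fail, there are $\eta>0$, $N$ and a smooth $v(t,\lambda)$, supported in $|t|\leq\lambda^{-\eta}$, such that $Q_Zv$ is flat, $\|v\|\geq\lambda^{-N}$ outside a set of finite measure, and
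\begin{equation}\label{quasi}
|(\hbar\partial_t)^j\partial_\lambda^iv|\leq C_{ij}\lambda^{N-(i+j)\eta},\qquad i,j\geq0.
\end{equation}
\end{proposition}

\begin{proof}
Assume (ii). Take $\chi_1\in C_c^\infty(\R^2)$, equal to $1$ near $0$ and supported where $e_0\neq0$ and $|t|<\delta$. Take $\chi$ such that $\chi_1=1$ near its support. Let $v_1$ be the result of applying the left quantization of $\chi_1$ to $v\in\cS(\R)$, so that $v_1\in C_c^\infty(-\delta,\delta)$. Up to terms $O(\lambda^{-\infty})\|v\|$, the calculus gives
\[
\|v-v_1\|+\|Q_Zv_1\|\leq C\big(\|Q_Zv\|+\|(1-\chi^w)v\|\big),\qquad\|Wv_1\|\leq C\|Q_Zv_1\|.
\]
The second inequality follows from \eqref{fact}, because $E$ is elliptic on the support of $\chi_1$. By Proposition \ref{dich}, $\|v_1\|\leq\lambda^N\|Wv_1\|$ outside a set of finite measure. This proves (iii), which clearly implies (i).

Suppose that (ii) fails. Let $v$ be the first component of either family in Proposition \ref{dich}\,(II). The other components equal $(\hbar D_t)^jv$ up to $O(\lambda^{-\infty})$. So $Wv$ and $Q_Zv$ are $O(\lambda^{-\infty})$, and they are flat for the second family. By interpolation, $\|v\|$ has a polynomial lower bound whenever the whole vector has one.

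On the support of $v$, the $b_j$ and their derivatives $(\lambda\partial_\lambda)^ib_j$ are $O(h^\kappa+y)$. Choose $\eta>0$ so small that they are $O(\lambda^{-k\eta})$, and that $\hbar\lambda^{(k+1)\eta}\leq1$ and $\eta\leq\kappa/2$. Put $\nabla=\lambda^\eta\hbar D_t$. Up to rapidly decreasing terms, the vector $\mathbf v=(\nabla^jv)_{j<k}$ satisfies $\nabla\mathbf v=C\mathbf v$, where $C$ is the companion matrix with entries $-\lambda^{j\eta}b_j$. All the derivatives $\nabla^j(\lambda\partial_\lambda)^iC$ are bounded on the support of $v$. By iteration, $\nabla^jv=O(\lambda^N)$ with $N$ independent of $j$.

For the first family this gives $(1-\chi^w)v=O(\lambda^{-\infty})$ for every $\chi$ equal to $1$ near $0$. This family exists for all large $\lambda$, so (i) fails. For the second family, the same iteration and \eqref{slow} give \eqref{quasi}.
\end{proof}

\section{Proof of the main results (Theorems \ref{main} and \ref{plane})}

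In Theorem \ref{main}, (ii) implies (i) by the Hahn--Banach theorem. We prove that (iii) implies (ii), and that (i) implies (iii).

\subsection{Sufficient condition}
Let $Q=P^*$, let $m$ be the degree of $q$ in $\xi$, and let $q_m$ be the part of $q$ of that degree. If $m=0$, then $P$ is a polynomial in $T=\partial_c$ and (ii) is elementary. So let $m\geq1$. A rotation of $(X,Y)$ preserves all three conditions. We may thus assume that $q_m(\xi,\cdot)\neq0$ for $\xi=(1,0)$ and for $\xi=(0,1)$.

Lemma \ref{line} then applies to the companion system of $\pi_\lambda(Q)$, and gives arcs $t_k$. It also applies after the semiclassical Fourier transform, which corresponds to a rotation by a right angle, and gives arcs $\sigma_l$. Fix $b\in(0,1)$ such that each of these arcs is either $o(\lambda^b)$ or of modulus $\gtrsim\lambda$. Consider the finitely many admissible curves
\begin{equation}\label{curves}
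Z=\lambda(\sigma_l,t_k),\qquad\sigma_l,\,t_k=o(\lambda^b).
\end{equation}
In Step 3 each of them with $Z'$ unbounded will be replaced by finitely many other curves. Regularity will be used only along the resulting finite set. Let $\Sigma$ be the union of the corresponding exceptional sets in Proposition \ref{micro}\,(iii). It has finite measure.

Let $u$ be smooth and supported in $|(p,c)|\leq\rho'$, where $\rho'\leq\rho$. The small number $\rho$ will depend only on $P$. The number $\rho'$ will be chosen last, and no constant depends on it. Put
\[
\hat u(\lambda)=\int u(g)\pi_\lambda(g)^{-1}\,dg,\qquad\text{so that}\qquad\widehat{Qu}(\lambda)=\pi_\lambda(Q)\hat u(\lambda).
\]
We call a quantity \emph{negligible} if for every $M$ it is at most
\[
C\lambda^{-M}\big(\|Qu\|_{C^K}+\|u\|_{L^1}\big)
\]
in modulus, with $C$ and $K$ depending on $M$. This property is unaffected by polynomial factors in $\lambda$. Integration by parts in $c$ shows that $\sup_p|\int Qu(p,c)e^{-i\lambda c}dc|$ is negligible.

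\smallskip
\emph{Step 1: the remote part of the phase plane.}
The kernel of $\hat u(\lambda)$ is $\tilde u(t-t',\lambda t',\lambda)$, where
\[
\tilde u(p_1,\eta,\lambda)=\iint u(p,c-p_1p_2/2)\,e^{-i\eta p_2-i\lambda c}\,dp_2\,dc .
\]
Therefore
\[
\lambda\|\hat u(\lambda)1_{|t|\geq\lambda^b}\|_{HS}^2=\iint_{|\eta|\geq\lambda^{1+b}}|\tilde u|^2\,dp_1\,d\eta .
\]
If $|\eta/\lambda-t_k|>1$ for all $k$, Lemma \ref{line} gives
\[
\|\tilde u(\cdot,\eta,\lambda)\|\leq(\lambda+|\eta|)^N\|\widetilde{Qu}(\cdot,\eta,\lambda)\|.
\]
At the other points with $|\eta|\geq\lambda^{1+b}$ we have $|\eta-\lambda t_k|\leq\lambda$ for an arc with $|t_k|\gtrsim\lambda$. Then $|(\lambda t_k)'|\gtrsim\lambda$, so for fixed $\eta$ these $\lambda$ form a set of uniformly bounded measure. On this set we use the bound $\sup_\lambda|\tilde u|^2\leq C\rho'\int|\tilde u|^2d\lambda$, which follows from the Cauchy--Schwarz inequality. (Small supports are used in this way to discard exceptional frequencies in \cite[Lemma 2.1]{CK}.) For $\lambda_1$ large we obtain
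\begin{equation}\label{remote}
\int_{\lambda_1}^\infty\|\hat u(\lambda)1_{|t|\geq\lambda^b}\|_{HS}^2\,\lambda\,d\lambda\leq C\|Qu\|_{C^K}^2+C\rho'\|u\|^2 .
\end{equation}
By rotation, the same holds with $hD_t$ in place of $t$.

\smallskip
\emph{Step 2: reduction to the curves \eqref{curves}.}
For $\zeta=(\sigma_0,t_0)$ consider the coherent state
\[
g^\hbar_\zeta(t)=(\pi\hbar)^{-1/4}\,e^{i\sigma_0(t-t_0)/\hbar-(t-t_0)^2/(2\hbar)}.
\]
We claim that
\begin{equation}\label{claim}
\|\hat u(\lambda)g^h_\zeta\|\ \text{ is negligible, uniformly for }|\sigma_0|,|t_0|\leq2\lambda^b,\ \lambda\notin\Sigma.
\end{equation}
The function $v=\hat u(\lambda)g^h_\zeta$ is a superposition, of total mass at most $\|u\|_{L^1}$, of coherent states centered within distance $\rho$ of $\zeta$. Moreover $\pi_\lambda(Q)v$ is negligible.

Suppose that $|t_0-t_k|>3\rho$ for all $k$. Multiply $v$ by a cutoff which is supported in $|t-t_0|\leq3\rho$ and equals $1$ for $|t-t_0|\leq2\rho$. The errors are negligible, so Lemma \ref{line} gives \eqref{claim}. The case in which $|\sigma_0-\sigma_l|>3\rho$ for all $l$ is the same.

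In the remaining case $|\zeta-Z/\lambda|<5\rho$ for one of the curves \eqref{curves}. Suppose $Z'$ is bounded. In the representation $\pi^{Z,I}_\lambda$, the function $v$ becomes a superposition of coherent states centered within $6\rho$ of the origin. If $\rho$ is small, $(1-\chi^w)v$ is negligible, and \eqref{reg} gives \eqref{claim}.

\smallskip
\emph{Step 3: curves with unbounded velocity.}
Now let $\mu=|Z'|\asymp\lambda^a$, with $0<a<1$. Adding to $Z$ a term $(\lambda^{-j},0)$ with a suitable $j\geq1$, we may assume that $q_m(Z',\lambda)$ is not identically zero. We work in $\pi^{Z,S}_\lambda$ with the standard frame, so $\hbar=\mu/\lambda$, and we transport $\hat u(\lambda)$ to this representation.

By \eqref{xi}, the disc $|\xi-Z|\leq6\rho\lambda$ becomes an ellipse contained in $|\sigma|\leq6\rho$, $|t|\leq6\rho\mu$. Up to $O(\lambda^{-\infty})$, the coherent state of Step 2 is therefore a superposition, of polynomially bounded mass, of states $g^\hbar_\zeta$ with $|\sigma_0|\leq7\rho$ and $|t_0|\leq7\rho\mu$. It suffices to show that $v=\hat u(\lambda)g_\zeta^\hbar$ is negligible for these $\zeta$ and for $\lambda\notin\Sigma$. By \eqref{rep},
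\begin{equation}\label{v}
v(t,\lambda)=(\pi\hbar)^{-1/4}\int u(p,c)\,e^{i\Psi}\,e^{-(t-t_0-s_1)^2/(2\hbar)}\,dp\,dc,
\end{equation}
where $s_1=Z'\cdot p$, $|s_2|\leq\rho$ and
\begin{equation}\label{Psi}
\Psi=-\lambda c-Z\cdot p+\hbar^{-1}\big[\sigma_0(t-t_0-s_1)-s_2(t-s_1/2)\big].
\end{equation}
To treat a value $\lambda_0$ we keep $\zeta$ fixed and let $\lambda$ vary in $[\lambda_0/2,2\lambda_0]$. The function $v$ is spread over a length of order $\rho\mu$, which is too large for \eqref{reg}. We shall cut it into pieces of bounded length.

The leading coefficient of $\pi^{Z,S}_\lambda(Q)$ is the non-zero complex arc $q_m(Z',\lambda)$. Apply Proposition \ref{normal} to the companion system, in the variable $t/\mu$. We get arcs $-\delta\mu=\tau_0<\dots<\tau_\nu=\delta\mu$, and the interior ones are $o(\mu)$. For $0<k<\nu$ put
\[
Z_k=Z+\hbar^{-1}S^{\mathsf T}(0,\tau_k).
\]
These are the curves which replace $Z$. We have $Z_k-Z=o(\lambda)$, hence $Z_k'-Z'=o(1)$. So $Z_k$ is admissible and $S$ is a frame for it. Translation of $t$ by $\tau_k$ transforms $\pi_\lambda^{Z,S}$ into $\pi_\lambda^{Z_k,S}$.

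Choose $d>0$ so that the cutoffs in \eqref{reg} for the pairs $(Z_k,S)$ equal $1$ on $|\zeta|\leq5d$, and so that each difference $|\tau_k-\tau_j|$ either tends to $0$ or eventually exceeds $10d$. We take $\rho$ small compared with $d$ and $\delta$. Then $v$ and its derivatives are negligible for $|t|\geq\delta\mu/2$. We claim that
\begin{equation}\label{gap}
\mathbf v=(\partial_t^jv)_{j<m}\ \text{ is negligible at distance at least $2d$ from all the }\tau_k .
\end{equation}

Let $[\alpha,\beta]$ be an interval of the subdivision of length greater than $10d$. Let $z$ be a component of $F^{-1}\mathbf v$, and $\omega$ the corresponding entry of $\Omega$. Then $(\partial_t-\omega)z$ is negligible, together with its $t$-derivatives. By symmetry assume $\re\omega\leq0$. If $z$ is negligible at one point, it is then negligible to the right of that point. This settles the case $\alpha=\tau_0$. Otherwise it is enough to find such a point in $J=[\alpha+d,\alpha+2d]$. On $J$ we have $r\geq d$, so that
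\begin{equation}\label{tder}
|\partial_t^j\omega|\leq C_j\lambda^N,\qquad|\partial_t^jz|\leq C_j\lambda^N\hbar^{-j}\|u\|_{L^1},
\end{equation}
with $N$ independent of $j$. By (S1) the maximum $\omega_*$ of $|\omega|$ on $J$ is an arc. There are two cases.

Suppose first that $\omega_*\gtrsim\lambda$. Interpolation and \eqref{tder} give $|\partial_t^j\omega|\leq C_j\omega_*^{3/2}$ on $J$. At a point where $|\omega|=\omega_*$, the equation therefore gives $\partial_t^jz=\omega^j(1+o(1))z$ up to a negligible term. By \eqref{tder}, at this point $|z|$ is at most $C_j\lambda^N(\lambda\hbar)^{-j}\|u\|_{L^1}$ plus a negligible term. Since $\lambda\hbar\asymp\lambda^a$ and $j$ is arbitrary, $z$ is negligible there.

Suppose next that $\omega_*=O(\lambda^{1-\eta})$ for some $\eta>0$. Call a function \emph{slowly varying} if its $j$th derivative in $\lambda$ is $O(\lambda^{N-j\eta'})$ for all $j$, with fixed $N$ and $\eta'>0$. By (c), $\Gamma=\exp\int_J\omega\,dt$ is slowly varying. Put
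\[
f_1(\lambda)=\Gamma\,z(\alpha+d,\lambda),\qquad f_2(\lambda)=z(\alpha+2d,\lambda).
\]
The difference $f_2-f_1$ is negligible. We show that, on the other hand, $f_1$ and $f_2$ oscillate in $\lambda$ with different frequencies. By \eqref{v}, up to negligible terms,
\[
f_j(\lambda)=\int u(p,c)\,a_j(p,\lambda)\,e^{i\Psi_j(p,c,\lambda)}\,dp\,dc,\qquad j=1,2,
\]
where $\Psi_j$ is \eqref{Psi} at $t=\alpha+jd$, and $a_j$ is supported where $|\alpha+jd-t_0-s_1|\leq\rho$. The $a_j$ are slowly varying, uniformly in $p$ and $\zeta$. Indeed $F^{-1}$ is a symbol, and $\partial_\lambda(\alpha-s_1)=O(\hbar)$, so each derivative of the Gaussian gains a factor $\hbar^{1/2}$.

The last term in \eqref{Psi} has $i$th derivative $O(\rho^2\lambda^{1-i})$ along $t=\alpha+jd$. Hence, on the support of $a_j$,
\[
\partial_\lambda\Psi_j=-c-s_1+O(\rho^2)=t_0-\alpha-jd+O(\rho),
\]
with constants independent of $\rho$. Also $\partial_\lambda^{i+1}\Psi_j=O(\hbar^i)$ for $i\geq1$. If $\rho/d$ is small, the derivatives of $\Psi_1$ and $\Psi_2$ differ by at least $d/2$, even at different points $(p,c)$. Let $0\leq\psi\in C_c^\infty(1/2,2)$ equal $1$ near $1$. Repeated integration by parts in $\lambda$ shows that $\int\psi(\lambda/\lambda_0)f_2\overline{f_1}\,d\lambda$ is bounded by the square of a negligible quantity. The same is then true of $\int\psi(\lambda/\lambda_0)|f_2|^2d\lambda$. Since $|f_2'|\leq\lambda^N\|u\|_{L^1}$, interpolation shows that $f_2(\lambda_0)$ is negligible. This proves \eqref{gap}.

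Group the interior $\tau_k$ into clusters of arcs whose differences tend to $0$, and choose one arc in each cluster. Let $\phi\in C_c^\infty(-4d,4d)$ equal $1$ on $[-3d,3d]$. By \eqref{gap}, $v$ is the sum of the functions $v_k=\phi(t-\tau_k)v$ over the chosen arcs, up to a negligible term, and each $\pi_\lambda^{Z,S}(Q)v_k$ is negligible. The coherent states in \eqref{v} have frequencies $|\sigma|\leq8\rho<d$. So after translation by $\tau_k$, the function $(1-\chi^w)v_k$ is negligible. By \eqref{reg} for $Z_k$, each $v_k$ is negligible when $\lambda\notin\Sigma$. The proof of \eqref{claim} is complete.

\smallskip
\emph{Step 4: conclusion.}
The projections on the states $g^h_\zeta$, integrated against $d\zeta/(2\pi h)$, add up to the identity. The part of this integral where $|t_0|>2\lambda^b$ is multiplication by a function not exceeding $1_{|t|\geq\lambda^b}+o(1)$, and similarly for $\sigma_0$ and $hD_t$. By \eqref{remote} and \eqref{claim} we get, for large $\lambda_1$,
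\[
\int_{(\lambda_1,\infty)\setminus\Sigma}\|\hat u(\lambda)\|_{HS}^2\,\lambda\,d\lambda\leq C\big(\|Qu\|_{C^K}^2+\|u\|_{L^1}^2+\rho'\|u\|^2\big).
\]
For every $\lambda$ we have $\lambda\|\hat u(\lambda)\|^2_{HS}\leq C\rho'\|u\|^2$. So the same bound holds for the integral over $(0,\infty)$. The negative $\lambda$ are treated by applying all of this to $Q_-$. Since $\|u\|_{L^1}^2\leq C\rho'\|u\|^2$, Plancherel's formula gives
\[
\|u\|^2\leq C\|P^*u\|_{C^K}^2+C\rho'\|u\|^2 .
\]
For small $\rho'$ this is (ii).

\subsection{Necessary condition}
If $P$ is locally solvable, H\"ormander's lemma \cite[Lemma 6.1.2]{Ho} gives a neighborhood $U$ of the origin and constants $C,K$ such that
\begin{equation}\label{horm}
\Big|\int f\overline\varphi\Big|\leq C\|f\|_{C^K}\|P^*\varphi\|_{C^K},\qquad f,\varphi\in C_c^\infty(U).
\end{equation}
Suppose that (iii) fails. Applying an automorphism if necessary, we may assume that $Q=P^*$ is not regular along some $Z$. Take $S$ and $v$ as in Proposition \ref{micro}, and $\psi$ as above. For large $\lambda_0$ put
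\[
u(p,c)=\int\psi(\lambda/\lambda_0)\langle\pi_\lambda^{Z,S}(p,c)v,v\rangle\,d\lambda=\int\psi(\lambda/\lambda_0)\,e^{i\lambda c+iZ\cdot p}\,a(p,\lambda)\,d\lambda,
\]
where, with $(s_1,s_2)=Sp$,
\[
a(p,\lambda)=\int e^{is_2t/\hbar}\,v(t+s_1/2,\lambda)\,\overline{v(t-s_1/2,\lambda)}\,dt .
\]
On compact sets, each derivative of $u$ is polynomially bounded in $\lambda_0$. Applying $Q$ replaces the first $v$ by $\pi_\lambda^{Z,S}(Q)v$, so each derivative of $Qu$ is $O(\lambda_0^{-\infty})$. Moreover $u(0)\geq\lambda_0^{-N}$.

We show that $u=O(\lambda_0^{-\infty})$ on compact sets not containing the origin. Let $\eps>0$. If $|s_1|\geq\eps$, then $a=0$ for large $\lambda$. If $|s_2|\geq\eps$, integration by parts in $t$ and \eqref{quasi} give $a=O(\lambda^{-\infty})$. By \eqref{frame}, this disposes of the points with $|p|\geq\eps$. It also allows us to insert in the integral a smooth cutoff to $|Z'\cdot p|\leq\eps/2$.

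For $j\geq1$ we have $\partial_\lambda^jS=O(\hbar\lambda^{1-j})$ and $\partial_\lambda^j(S/\hbar)=O(\lambda^{1-j})$, while $|t|\leq\lambda^{-\eta}$ in the integral defining $a$. So \eqref{quasi} shows that $a$ is slowly varying. The cutoff is slowly varying too, since $Z^{(j+1)}=O(\hbar^j)$. If $|c|\geq\eps$, the derivative $c+Z'\cdot p$ of the phase is at least $\eps/2$ in modulus. Integration by parts in $\lambda$ then gives the assertion. By interpolation it holds for the derivatives of $u$ as well.

Let $\varphi$ be the product of $u$ with a function in $C_c^\infty(U)$ equal to $1$ near the origin. Then $\|\varphi\|\geq\lambda_0^{-N}$, $\|\varphi\|_{C^K}\leq\lambda_0^N$ and $\|P^*\varphi\|_{C^K}=O(\lambda_0^{-\infty})$. This contradicts \eqref{horm} with $f=\varphi$, and Theorem \ref{main} is proved.

\subsection{Operators in the plane}
We prove Theorem \ref{plane}; the case $m=0$ is trivial. Write $P^*(t,D_t,\pm\lambda)v=0$ as a system for the vector $(\lambda^{-j}D_t^jv)_{j<m}$. Its matrix is of class $\cA$ and is $O(\lambda)$. By Proposition \ref{dich}, the estimate \eqref{planeest} holds along a sequence exactly when case (I) occurs, and it then holds outside a set of finite measure.

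Suppose (I) occurs for both signs. Let $u$ be a test function supported in $|t|<\delta$, $|x|<\rho'$. Taking the Fourier transform in $x$, we get $\|u\|^2\leq C\|P^*u\|_{C^K}^2+C\rho'\|u\|^2$, where the last term accounts for the exceptional frequencies. So $P$ is locally solvable.

Suppose (II) occurs for one sign. Let $v$ be the first component of $V$, and put
\[
u(t,x)=\int\psi(\lambda/\lambda_0)\,e^{\pm i\lambda x}\,v(t,\lambda)\,d\lambda .
\]
This function is supported in $|t|\leq C\lambda_0^{-\kappa}$, and $\|u\|\geq\lambda_0^{-N}$ by Plancherel's formula. By \eqref{slow}, it is $O(\lambda_0^{-\infty}|x|^{-1})$ for $|x|\geq\eps$. Its derivatives are polynomially bounded, and those of $P^*u$ are $O(\lambda_0^{-\infty})$. As before, a cutoff of $u$ violates \eqref{horm}. This completes the proof.

\section{Examples and remarks}

\begin{remark}\label{sequence}
Suppose that for each sign the estimate
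\[
\|v\|\leq\lambda^N\|\pi_\lambda(Q_\pm)v\|,\qquad v\in\cS(\R),
\]
holds along one sequence $\lambda\to+\infty$, however sparse. Then \eqref{reg} holds along every admissible curve, so $P$ is locally solvable. This may be compared with the sufficient conditions in \cite{Co,W2}, which require inverses for all representations in general position, or for all large $|\lambda|$.
\end{remark}

\begin{example}[\textbf{Homogeneous operators and their perturbations}, cf.\ Corwin and Rothschild \cite{CR}, Stein \cite{St}]
Let $P$ be homogeneous, and suppose $\pi_1(Q_\pm)f=0$ for one sign and some $0\neq f\in\cS(\R)$. The functions $\lambda^{1/4}f(\lambda^{1/2}t)$ violate \eqref{reg} along $Z=0$. We recover the necessary condition of \cite{CR}.

This applies to $X^2+Y^2+iT$. For $P=X^2+Y^2+iT+a$, on the other hand, the operators $\pi_\lambda(Q_\pm)$ are normal, with eigenvalues $\bar a-(2j+1\pm1)\lambda$, $j\geq0$. By Remark \ref{sequence}, $P$ is locally solvable when $a\neq0$, in agreement with \cite{St}.
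\end{example}

\begin{example}[\textbf{Moving null vectors}]
We return to \eqref{ex}. Up to a sign, $\pi_\lambda(Q_+)$ is a product of operators $\partial_t-\lambda t-\alpha$, with $\alpha\in\C$. Each is bounded below by $(2\lambda)^{1/2}$, so $Q_+$ is regular along every admissible curve. Again up to a sign,
\[
\pi_\lambda(Q_-)=\prod_{j=1}^n(\partial_t+\lambda t-\alpha_j),\qquad\alpha_j=c_j\lambda^{k/n},
\]
with distinct $c_j\neq0$. The kernel is spanned by $n$ coherent states $g_j$, centered at $\xi=Z_j=(\im\alpha_j,\re\alpha_j)$. By \eqref{xi}, in a frame for a curve $Z$ the Wigner function of $g_j$ is a Gaussian whose principal widths are of order $\lambda^{-1/2}$ and $\lambda^{-1/2}(1+|Z'|)$.

If $2k<3n$, take $Z=Z_j$. Both widths are negative powers of $\lambda$, so $g_j$ violates \eqref{reg}. Hence $P$ is not locally solvable.

If $2k\geq3n$, let $Z$ be any admissible curve, and take $0\leq\chi\leq1$ supported in $|\zeta|\leq\eps$. If $|Z_j-Z|/\lambda\to\infty$, then $\|\chi^wg_j\|\to0$. Otherwise $|Z'|\gtrsim\lambda^{1/2}$. In the standard frame $g_j$ is then spread over a length $\gtrsim1$ in $t$, and $\|\chi^wg_j\|\leq C\eps^{1/2}+o(1)$. The $g_j$ are asymptotically orthonormal. So for small $\eps$ we have $\|v\|\leq2\|(1-\chi^w)v\|$ on the kernel. Each factor of $\pi_\lambda(Q_-)$ has a right inverse of norm $(2\lambda)^{-1/2}$, so any $v$ lies within $\|\pi_\lambda(Q_-)v\|$ of the kernel. Thus \eqref{reg} holds, and $P$ is locally solvable.

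The dependence of the frame on $Z'$ therefore cannot be removed from Theorem \ref{main}.
\end{example}

\begin{example}[\textbf{Double characteristics in the plane}, cf.\ Gilioli and Treves \cite{GT}, Christ, Karadzhov and M\"uller \cite{CKM}]
Theorem \ref{plane} applies to the operators
\[
(\partial_t-ib_1t^k\partial_x)(\partial_t-ib_2t^k\partial_x)+ia(t)t^{k-1}\partial_x,\qquad k\geq1,
\]
with $a$ analytic. For real constants $a,b_1,b_2$ and odd $k$, the exceptional values were found in \cite{GT}. For the families with variable $a$ studied in \cite{CKM}, solvability fails when one eigenvalue of the reduced operator vanishes to infinite order. The flatness of the maximal minors of $\cM$ takes the place of that condition for arbitrary order and multiplicity.
\end{example}

\end{document}
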